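# The positive mass theorem for asymptotically anti-de Sitter initial data with arbitrary ends, without a spin assumption

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the spacetime positive mass theorem with negative cosmological constant in every dimension n ≥ 3, with no spin assumption and no condition on the other ends beyond completeness. The inequality includes linear and angular momentum. The mass vector is future timelike unless the data form a slice of anti-de Sitter space. In the time-symmetric case this removes the spin hypothesis from both the positivity and the rigidity statement of Chai and Wan.

## 1. Results

Let $(M^n,g,k)$, $n\ge3$, be a smooth initial data set. Put
$$\pi=k-(\operatorname{tr}k)g,\qquad 2\mu=R_g+n(n-1)+(\operatorname{tr}k)^2-|k|^2,\qquad J=\operatorname{div}\pi .$$
The dominant energy condition (DEC) is $\mu\ge|J|$. For $k=0$ it reads $R_g\ge-n(n-1)$.

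Let $(\mathbb H^n,b)$ be the unit hyperboloid, with ambient coordinates $(y^0,y)$, and set $r=y^0$. Anti-de Sitter space (AdS) is $(\mathbb R\times\mathbb H^n,-r^2dT^2+b)$. Its Killing fields correspond to *model pairs* $(V,X)$, where $V\in\operatorname{span}(y^0,\dots,y^n)$ and $X$ is a Killing field of $b$.

An *AdS end* is a closed subset $\mathcal E\subset M$, identified with $\{r\ge r_0\}$, on which $\gamma=g-b$ and $k$ satisfy
$$|\gamma|+|\nabla\gamma|+|\nabla^2\gamma|+|k|+|\nabla k|=O(r^{-\tau}),\quad \tau>\tfrac n2,\qquad r(|\mu|+|J|)\in L^1(\mathcal E).$$
Its charges are
$$\mathcal H(V,X)=\lim_{\rho\to\infty}\int_{r=\rho}\Big(\tfrac12\big[V(\operatorname{div}\gamma-d\operatorname{tr}\gamma)-\gamma(\nabla V,\cdot)+\operatorname{tr}\gamma\,dV\big]+\pi(X,\cdot)\Big)(\nu),$$
computed with $b$. Write
$$E=\mathcal H(y^0,0),\qquad \mathbf C_i=\mathcal H(y^i,0),$$
$$\mathbf P_i=\mathcal H(0,y^0\nabla y^i-y^i\nabla y^0),\qquad \mathbf J_{ij}=\mathcal H(0,y^i\nabla y^j-y^j\nabla y^i).$$
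The vector $2(E,\mathbf C)$ is the mass functional of [CW].

**Theorem 1.** *Let $(M^n,g,k)$, $n\ge3$, be connected, complete and without boundary. Assume DEC, and let $\mathcal E$ be an AdS end.*

*(a) For all orthonormal $\omega,v\in\mathbb R^n$,*
$$E+\mathbf C\cdot\omega+\mathbf P\cdot v+\mathbf J(\omega,v)\ge0. \tag{1}$$
*In particular $E\ge|\mathbf C|$, $E\ge|\mathbf P|$ and $E\ge\|\mathbf J\|_{\rm op}$.*

*(b) $E=|\mathbf C|$ if and only if $(M,g,k)$ is an entire spacelike graph in AdS. In that case all charges vanish.*

**Corollary 2.** *Let $(M^n,g)$ be connected, complete and without boundary, with $R_g\ge-n(n-1)$ and an asymptotically hyperbolic end as above. Then the mass functional of that end is timelike future-directed or zero. It is zero exactly when $(M,g)$ is hyperbolic space.*

Part (a) follows from a statement that needs hypotheses only within a finite distance of the end.

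**Theorem 3.** *Suppose an AdS end satisfies DEC and violates (1). Then there is $D<\infty$, depending only on the end, with the following property. In any data set without boundary containing this end, the set $\{p\notin\operatorname{int}\mathcal E:\operatorname{dist}(p,\mathcal E)\le D\}$ is noncompact or contains a point where DEC fails.*

### Previous results

For $k=0$:

- Chai and Wan [CW] obtained Corollary 2 for spin manifolds, extending theorems of Wang and of Chruściel–Herzlich.
- Without spin, $E\ge|\mathbf C|$ is known in all dimensions by Hirsch–Khuri–Lesourd–Zhang [HKLZ], and with arbitrary ends by Tsang [T] for $n\ge4$. Both use Brendle–Wang [BW].
- Non-spin rigidity for one end is due to Huang–Jang–Martin [HJM]. With arbitrary ends, Shi–Sun–Wang [SSW] prove it under Wang's asymptotics and the global hypothesis $\operatorname{Ric}+(n-1)g\in L^2(M)$.

For general $k$, positivity for spin manifolds is due to Maerten [Ma] and Chruściel–Maerten–Tod [CMT], with rigidity by Hirsch–Zhang (see [HKLZ, §2.2]). The non-spin spacetime theorems of [HKLZ, T] concern zero cosmological constant. The AdS theorem is described in [HKLZ, §1] as "completely unknown in the non-spin setting".

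### What is new

Theorem 1 proves the non-spin AdS theorem in all dimensions, with arbitrary ends and with rigidity. Even for $k=0$, Corollary 2 removes the $L^2$ hypothesis of [SSW].

Two limits should be noted. We assume $C^2$ decay with $\tau>n/2$, which is weaker than the assumptions of [T, SSW] but stronger than the $C^1$ decay stated in [CW]. We also do not claim the further inequalities between several angular momenta that spinors give when $n\ge4$.

### Method and credit

A violation of (1) produces a box with a horospherical lid and two untrapped walls (§3). We double the box across the lid and find a stable, possibly singular, marginally outer trapped surface (MOTS) between the walls (§5). A dimension descent with a vector-valued potential (§4) rules this surface out. Rigidity is proved in §6.

Several ideas are borrowed.

- Descent through MOTS comes from [EHLS], and shielding from [LUY]. The $\mu$-bubbles are Gromov's.
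- A potential independent of $k$ appears in the spinorial work [CLZ].
- Shielding singular sets with superharmonic functions follows [BHHSZ, BW, BZ]. We prove the version we need.
- Averaging a mass aspect by moving a torus appears in Brendle and Hung's work on the Horowitz–Myers conjecture. Doubling goes back to Gromov and Lawson.
- The multiplier method for rigidity follows Bartnik and [HL, HJM], with the modified constraint operator of Corvino–Huang.

## 2. Tools on the end

We may assume $\tau<n-1$. Fix $\sigma\in(0,1)$ with $\tau':=(n+\sigma)/2<\tau$. Set $r=r_0$ off $\mathcal E$. Fix a cutoff $\vartheta$ that vanishes off $\mathcal E$ and near $\partial\mathcal E$, and equals $1$ for $r\ge2r_0$. Fix also a cutoff $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

Given $\omega$ and an orthonormal basis $v=v_1,\dots,v_{n-1}$ of $\omega^\perp$, define a *half-space chart* by $1/z=y^0+\omega\cdot y$ and $x^i=z\,v_i\cdot y$. Then
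$$b=z^{-2}(dx^2+dz^2),\qquad r=\frac{1+|x|^2+z^2}{2z},$$
and (1) says $\mathcal H(1/z,\partial_1)\ge0$. We call such a pair $(1/z,\partial_1)$ a *null pair*. Put $t=-\log z$. Tensor components refer to the frame $e_0=\partial_t$, $e_i=z\partial_i$.

For $\xi=(\gamma,\pi)$, let $|\xi|_*$ be the pointwise norm of the 2-jet of $\gamma$ and the 1-jet of $\pi$. Put $\|\xi\|_s=\sup r^s|\xi|_*$. For a pair $f$ consisting of a function and a 1-form, put $\|f\|_s=\sup r^s(|f|+|\nabla f|)$.

Write $(\mu,J)=\mathcal L\xi+Q(\xi)$, where $\mathcal L$ is the linearization at $(b,0)$ and $Q$ vanishes to second order in the jet of $\xi$. The charge integrand has divergence $\langle(V,X),\mathcal L\xi\rangle$. After extending $\xi$ smoothly to $\mathbb H^n$, we therefore have
$$\mathcal H(V,X)=\int_{\mathbb H^n}\langle(V,X),\mathcal L\xi\rangle , \tag{2}$$
and the integral converges absolutely.

Suppose $\gamma_{00}=2\alpha$, $\gamma_{0i}=\beta_i$ and $\gamma_{ij}=0$. The horospheres $\{t=\text{const}\}$ then have linearized mean curvature $\delta H=-(n-1)\alpha-e_i\beta_i$, and $\delta R=-2(\partial_t+n)\delta H-2e_ie_i\alpha$. The components of $\mathcal L\xi$ are
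$$\begin{aligned}
\delta\mu&=(n-1)(\partial_t+n)\alpha+e_i\big((\partial_t+n-1)\beta_i-e_i\alpha\big),\\
\delta J_i&=(\partial_t+n)\pi_{0i}+e_j\pi_{ij},\\
\delta J_0&=(\partial_t+n-1)\pi_{00}+e_i\pi_{0i}-\pi_{ii}.
\end{aligned}\tag{3}$$

**Lemma 4.** *For each half-space chart there is a linear operator $\mathcal T$ on smooth compactly supported pairs $f$ such that $\mathcal L\mathcal Tf=f$ and:*

1. *$\|\mathcal Tf\|_s\le C_s\|f\|_s$ for $0\le s<n-1$.*
2. *$\mathcal Tf(x,z)=0$ unless $(x,z')$ lies within distance $3$ of $\operatorname{supp}f$ for some $z'\ge z$. If $\operatorname{supp}f\subset B_1((0,z_0))$, then $|\mathcal Tf|_*\le C\|f\|_0(z/z_0)^{n-1}$.*
3. *For small $z$, the components $\gamma_{ij},\pi_{ij}$ of $\mathcal Tf$ vanish. The components $\gamma_{00},\pi_{0i}$ have the form $z^nc(x)$, and $\gamma_{0i},\pi_{00}$ have the form $z^{n-1}c(x)+z^{n+1}c'(x)$, with $c,c'\in C_c^\infty$.*

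*Proof.* We first gain derivatives. Split $f$ by a uniform partition of unity subordinate to unit balls. The operator
$$(u,Y)\mapsto\mathcal L(ub,L_Yb)=\big(\tfrac{n-1}2(-\Delta u+nu),\ \operatorname{div}L_Yb\big)$$
is strongly elliptic, and its Dirichlet problem is uniquely solvable. Solve it for each piece on the concentric ball of radius $3$, and cut off the solution between radii $3/2$ and $2$.

By elliptic estimates, the sum $\xi'$ of the resulting pairs satisfies $\|\xi'\|_s\le C\|f\|_s$. The remainder $\tilde f=f-\mathcal L\xi'$ consists of commutator terms supported where the local equations are homogeneous. So every derivative of $\tilde f$ is bounded by $Cr^{-s}\|f\|_s$.

Let $I_\kappa u=\int_{-\infty}^te^{-\kappa(t-t')}u(x,t')\,dt'$. We have $e_iI_\kappa=I_{\kappa+1}e_i$, $\partial_tI_\kappa=I_\kappa\partial_t$ and $|\partial_t\log r|\le1$. Hence $I_\kappa$ preserves these weighted bounds when $s<\kappa$. By (3), the pair with
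$$\alpha=\frac{I_n\tilde f_\mu}{n-1},\quad \beta_i=I_{n-1}e_i\alpha,\quad \pi_{0i}=I_n\tilde f_i,\quad \pi_{00}=I_{n-1}(\tilde f_0-e_i\pi_{0i}),\quad\pi_{ij}=0$$
solves $\mathcal L\xi''=\tilde f$. Set $\mathcal Tf=\xi'+\xi''$. Properties 2 and 3 can be read off from these formulas. ∎

Under $(g',k')=(e^{2\psi}g,e^\psi k)$ we have $J'=e^{-\psi}(J+(n-1)k(\nabla\psi,\cdot))$. The conformal formula for $R$ and the inequality $e^{2\psi}-1\ge2\psi$ then give
$$e^{2\psi}(\mu'-|J'|)\ge\mu-|J|+(n-1)\big(\mathcal P\psi-n|d\psi|^2\big), \tag{4}$$
where $\mathcal P\psi=-\Delta\psi+n\psi-|k||d\psi|$. The operator $\mathcal P$ is superadditive. We also record
$$(-\Delta_b+n)r^{-s}=(n-s)(s+1)r^{-s}+s(s+1)r^{-s-2}. \tag{5}$$

**Lemma 5.** *There is a smooth $w_0>0$ on $M$, constant off $\mathcal E$ and equal to $r^{-n}-r^{-n-\sigma}$ for large $r$, with $\mathcal Pw_0\ge cr^{-n-\sigma}$. This holds with one constant $c>0$ for $(b,0)$ and for all data close to $(g,k)$ in $\|\cdot\|_{\tau'}$ on $\mathcal E$.*

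*Proof.* By (5), $u=r^{-n}-r^{-n-\sigma}$ satisfies the inequality for $r\ge r_1$, with $r_1$ large. Take $w_0=\Theta(u)$, extended inward as a constant. Here $\Theta$ is concave and nondecreasing, is the identity near $0$, and is constant beyond $u(r_1)/2$. Then $\mathcal Pw_0\ge\Theta'\mathcal Pu+n(\Theta-u\Theta')$, which gives the claim. ∎

The conformal change $\psi=\epsilon w_0$ changes the charges by $O(\epsilon)$. By (4), for small $\epsilon$ it repairs a DEC deficit of size $c\epsilon r^{-n-\sigma}$.

## 3. From a negative charge to a box

Mean curvatures of boundary faces are taken with respect to outward normals.

**Proposition 6.** *Suppose $\mathcal E$ satisfies DEC and $\mathcal H(1/z,\partial_1)<0$. We can modify the data on $\mathcal E$, rescale them off $\mathcal E$ by a constant $\ge1$, and identify opposite faces of a large cube in $x'=(x^2,\dots,x^{n-1})$, so that the following holds.*

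*There are two walls $W_\pm$ close to $\{x^1=\pm3L\}$ and a compact lid close to $\{z=\delta\}$. Let $\mathcal B$ consist of $M\setminus\mathcal E$ and the part of $\mathcal E$ between the walls on the large-$z$ side of the lid. Then:*

- **(B1)** *$\mu-|J|\ge c>0$ on $\mathcal B\cap\mathcal E$, and at each point off $\mathcal E$ where DEC originally held.*
- **(B2)** *$H\pm\operatorname{tr}_{W_\pm}k>0$ on $W_\pm$.*
- **(B3)** *$H>n-1+|k(\nu,\cdot)^\top|$ on the lid.*
- **(B4)** *Where the lid meets a wall, they are transverse and their outward normals have negative inner product.*

*All choices depend only on the end.*

*Proof.* **Step 1: localization.** Let $\chi_j=\chi(r/j)$ and
$$\xi_j=\chi_j\xi-\mathcal T\big(\mathcal L(\chi_j\xi)-\chi_j\mathcal L\xi\big).$$
The commutator has $\|\cdot\|_{\tau'}$-norm $O(j^{\tau'-\tau})$. So $\|\xi_j-\xi\|_{\tau'}\to0$, and $\mathcal L\xi_j=\chi_j\mathcal L\xi$.

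Let $(g_j,k_j)$ be the data defined by $\xi+\vartheta(\xi_j-\xi)$. Where $\vartheta=1$,
$$(\mu_j,J_j)-\chi_j(\mu,J)=Q(\xi_j)-\chi_jQ(\xi)=o(1)\,r^{-n-\sigma}.$$
On the rest of $\mathcal E$ the constraints converge uniformly. Hence $\mu_j-|J_j|\ge-o(1)r^{-n-\sigma}$ on $\mathcal E$.

The pair $\xi_j$ vanishes for large $|x|+z$ and has the form in Lemma 4(3) for small $z$. Define $\mathfrak m_j(x)$ and $p_i(x)$ by
$$H_{\{z=\text{const}\}}=n-1-z^n\mathfrak m_j+O(z^{n+1}),\qquad \pi_{0i}=z^np_i .$$
The $e_0$-component of the charge integrand is $z^{-1}((n-1)\alpha+\frac12e_i\beta_i+\pi_{01})$, and $e_i\beta_i$ integrates to zero in $x$. The divergence theorem and (2) give
$$\int(\mathfrak m_j+p_1)\,dx=\int\chi_j\langle(1/z,\partial_1),\mathcal L\xi\rangle\longrightarrow\mathcal H(1/z,\partial_1)<0 .$$

**Step 2: strict DEC.** Let $\Gamma(s)=s^n(1+s^\sigma)^{-n/\sigma}$, where $s=z/L$. On functions of $z$ we have $-\Delta_b+n=(1-\partial_t)(\partial_t+n)$. The function $(\partial_t+n)\Gamma=ns^\sigma\Gamma/(1+s^\sigma)$ is decreasing in $t$. Therefore
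$$(-\Delta_b+n)\Gamma\ge c\min(s,1)^{n+\sigma}.$$
Apply to $(g_j,k_j)$ the conformal change
$$\psi=\epsilon\,\chi(|x|/L)\,w_0+L^{-1}\vartheta\,\Gamma(z/L),$$
with $\psi=\epsilon w_0$ off $\mathcal E$. Choose $\epsilon$ small, then $j$ large, then $L$ large. We check (4) in two regions.

The part of $\mathcal E$ where $(g_j,k_j)\ne(b,0)$ or $\vartheta\ne1$ is bounded in $(x,z)$, independently of $L$. There the first summand of $\psi$ repairs the deficit and leaves a surplus $cz^{n+\sigma}$. The second summand costs at most $CL^{-1}z^{n+1}$.

On the rest of $\mathcal E$, the second summand contributes at least $cL^{-1}\min(s,1)^{n+\sigma}$. The derivatives of $\chi(|x|/L)$ cost at most
$$C(s+s^2)r^{-n}\le CL^{-n}\min(s,1)^{n+1}.$$

Thus the new data satisfy
$$\mu-|J|\ge c\min(z,1)^{n+\sigma}\quad\text{on }\mathcal E, \tag{6}$$
and (B1) holds off $\mathcal E$.

For $|x|\ge2L$ we now have $k=0$ and $g=e^{2\psi(z)}b$. So we may restrict $x'$ to $[-3L,3L]^{n-2}$ and make it periodic. Let $B=[-3L,3L]\times\mathbb T^{n-2}$.

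As $z\to0$ we have $|\xi|_*=O(z^{n-1})$ and $\pi_{0i}=z^np_i+o(z^n)$. The horospheres have $H=n-1-z^n\mathfrak m+o(z^n)$, where
$$\mathfrak m=\mathfrak m_j+(n^2-1)\Big(\epsilon\chi(|x|/L)\,2^n(1+|x|^2)^{-n}+L^{-1-n}\Big).$$
The added term has integral $O(\epsilon)+O(L^{-2})$ over $B$. So $\int_B(\mathfrak m+p_1)<0$.

**Step 3: moving the momentum flux to a wall.** For indices $A,A'\ge2$, define a symmetric matrix $S(x)$ by
$$S_{AA'}=0,\qquad S_{1A}=\int_{-3L}^{x^1}p_A,\qquad S_{11}=\int_{-3L}^{x^1}(p_1-\partial_AS_{1A}).$$
Then $\partial_jS_{ij}=p_i$, $S=0$ near $x^1=-3L$, and $\int_{x^1=3L}S_{11}=\int_Bp_1$.

Since $\int_B(\mathfrak m+p_1)<0$, there is $c_0>0$ for which the Neumann problem
$$\Delta_x\varphi=-\mathfrak m-c_0,\qquad \partial_1\varphi|_{x^1=3L}=S_{11}+c_0,\qquad\partial_1\varphi|_{x^1=-3L}=-c_0$$
is solvable on $B$. Extend $\varphi$ smoothly a little beyond $B$.

Let $\delta$ be small, $\zeta=\chi(z/2\delta)$ and $\dot\zeta=\partial_t\zeta$. On $z\ge\delta/2$, add to $\pi$ the tensor
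$$\pi'_{0i}=-\zeta z^np_i,\qquad\pi'_{ij}=\dot\zeta z^{n-1}S_{ij},\qquad\pi'_{00}=\zeta z^{n-1}\operatorname{tr}S .$$
By (3), $\operatorname{div}_b\pi'=O(\delta^{n+1})$. All quadratic errors are $O(\delta^{2n-2})=O(\delta^{n+1})$. So $\mu$ and $J$ change by $O(\delta^{n+1})$.

**Step 4: the faces.** The lid is $\{t=-\log\delta+\delta^{n-2}\varphi(x)\}$. On it,
$$H=n-1-\delta^n(\mathfrak m+\Delta_x\varphi)+o(\delta^n)=n-1+c_0\delta^n+o(\delta^n).$$
Also $|k(\nu,\cdot)^\top|=o(\delta^n)$, because the leading term of $\pi_{0i}$ has been cancelled. This gives (B3).

Let $W_-=\{x^1=-3L\}$ and
$$W_+=\Big\{x^1=3L-S_{11}(3L,x')\int_z^\infty s^{n-1}\zeta(s)\,ds\Big\}.$$
The outward normal of $W_+$ is $\nu=e_1+z^{n-1}\zeta S_{11}e_0+O(\delta^n)$, and
$$H=z^{n-1}\dot\zeta S_{11}+O(\delta^{n+1}),\qquad \operatorname{tr}_{W_+}k=-\pi(\nu,\nu)=-z^{n-1}\dot\zeta S_{11}+O(\delta^{n+1}).$$
Both quantities vanish on $W_-$ and on $W_+\cap\{z\ge4\delta\}$.

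Near the walls, the normal of the lid is $e_0-\delta^{n-1}\partial_i\varphi\,e_i+o(\delta^{n-1})$. Its inner product with either wall normal is $-c_0\delta^{n-1}+o(\delta^{n-1})$. This gives (B4).

Finally add $C_1\delta^{n+1}\varpi(x^1)(1+z)^{-1}g$ to $k$. Here $\varpi=\pm1$ near $\pm3L$, $\varpi=0$ on $[-2L,2L]$, and $C_1$ is large and independent of $\delta$. This gives (B2) and does not affect (B3). The total change in $\mu$ and $J$ is $O(\delta^{n+1})$. Since $\sigma<1$, (6) gives (B1) for small $\delta$. ∎

## 4. Dimension descent

Let $\|\cdot\|$ denote the trace norm of a linear map, that is, the sum of its singular values. For $F=(F_1,F')$ and a hypersurface $\Sigma$ with unit normal $\nu$,
$$|\partial_\nu F_1|+\|d_\Sigma F'\|\le\|dF\|. \tag{7}$$
This follows from the duality between the trace norm and the operator norm.

Fix smooth, bounded, even, 3-Lipschitz functions $\Psi_m$, nondecreasing on $[0,\infty)$, with $\Psi_m(s)\le s^2/m$ and equality for $|s|\le m$. For $\Psi=0$ or $\Psi=\Psi_m$, put
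$$\mathcal S_\epsilon(F)=\Psi(F_1)+(1-\epsilon)|F|^2-2\|dF\|-\epsilon .$$
For a positive function $w$, put
$$\mathcal W_\Lambda(w)=-\frac{\Delta w+\Lambda|\nabla w|}{w}+\frac{|\nabla w|^2}{2w^2}.$$

**Definition.** Let $q$ be a continuous function on a Riemannian manifold $X^m$, possibly incomplete or disconnected. A *$\Psi$-shield for $q$* is an open set $U\Subset X$ together with a map $F=\lambda G:U\to\mathbb R^m$ such that:

- $\lambda>0$ is smooth on $U$ and tends to $\infty$ at $\partial U$;
- $G$ is smooth near $\overline U$ and nonzero on $\partial U$;
- $\#(U\cap G^{-1}(y))$ is odd for almost all small $y$;
- $q+\mathcal S_\epsilon(F)\ge0$ on $U$ for some $\epsilon>0$.

A *singular hypersurface* is a smooth embedded $\Sigma^m\subset N^{m+1}$ with bounded mean curvature such that $\overline\Sigma\setminus\Sigma$ is closed and has Hausdorff dimension at most $m-7$. This set is empty if $m\le6$.

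An *ambient shield* for a bounded continuous $q$ on $\Sigma$ is defined in the same way, with $U\Subset N$ and with $\lambda,G$ defined in $N$. We require $G\neq0$ only on $\overline\Sigma\cap\partial U$, count preimages in $\Sigma\cap U$, and impose the inequality on $\Sigma\cap U$ with $d=d_\Sigma$.

**Lemma 7.** *Suppose $q$ has an ambient $\Psi$-shield, and let $\Lambda\ge0$. Then there is a smooth $w>0$ on $\Sigma$ such that $q+\mathcal W_\Lambda(w)$ has a $\Psi$-shield on the manifold $\Sigma$.*

*Proof.* Let $S=(\overline\Sigma\setminus\Sigma)\cap\overline U$. If $S=\emptyset$, take $w=1$. Otherwise $m\ge7$. We may assume $\epsilon\le1/8$.

On $\Sigma\cap U$ we have $\lambda^2+|d\lambda|\le C(1+|F|^2)$. Near $\partial U$ this follows from the shield inequality and $G\ne0$, and elsewhere from compactness. So replacing $G$ by $G-y$, with $y$ small, preserves the inequality after halving $\epsilon$. The set $G(S)$ has measure zero. We may therefore assume that $G\ne0$ on $S$, and that $G|_{\Sigma\cap U}$ has an odd number of zeros, all nondegenerate.

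Choose a neighbourhood $O$ of $S$ and a smooth positive multiple $\hat G$ of $G$ with $|\hat G|\le1$, and $|\hat G|=1$ on $O$. Let $C_0=\sup_U\|d\hat G\|$.

Put $p=m-9/4$. Let $\rho$ be the ambient distance from a point of $S$. Since $H$ is bounded,
$$\Delta_\Sigma\rho^{-p}\le-p\big(\tfrac14-C\rho\big)\rho^{-p-2}$$
for small $\rho$. Let $\phi(\rho)$ be $\rho^{-p}$ cut off at a fixed small radius. Then $\Delta\phi+\Lambda|\nabla\phi|+4C_0^2\phi\le C$ on $\Sigma$, uniformly in the centre.

Fix a small $\eta>0$. Since $p-9/2>m-7$, we can cover $S$ by finitely many balls $B(x_j,r_j)$, with $x_j\in S$ and $\sum r_j^{p-9/2}$ as small as we like. Put $u=\sum r_j^{p-9/2}\phi(\rho_j)$ and $w=\eta^4+u$. For a fine enough cover,

- $\Delta u+\Lambda|\nabla u|+4C_0^2u\le\eta^5$;
- $u\le\eta^4$ outside $O$;
- $u^{1/4}\ge3^{-p/4}r_j^{-9/8}\ge16/r_j>1$ on $B(x_j,3r_j)$.

Take the minimum of the radial cutoffs that rise linearly from $0$ to $1$ on $r_j\le\rho_j\le2r_j$, and smooth it. We obtain $\beta$, with values in $[0,1]$, that vanishes near $S$, equals $1$ outside $\bigcup B(x_j,3r_j)$, and satisfies $|d\beta|\le w^{1/4}/8$.

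On $\tilde U=\Sigma\cap U\cap\{\beta>0\}\Subset\Sigma$, define
$$\ell=w^{1/4}/\beta,\qquad\tilde F=F+\ell\hat G .$$
This has the form and the degree required of a shield. Moreover
$$2|d\ell|\le\tfrac12\ell|d\log w|+\tfrac14\ell^2\le\tfrac12|d\log w|^2+\tfrac38\ell^2 .$$
Since $|\tilde F_1|\ge|F_1|$ and $|\tilde F|^2\ge|F|^2+\ell^2|\hat G|^2$, we get
$$q+\mathcal W_\Lambda(w)+\mathcal S_\epsilon(\tilde F)\ge\frac{4C_0^2u}{w}-\eta+\tfrac78\ell^2|\hat G|^2-\tfrac38\ell^2-2C_0\ell .$$
If $u\le\eta^4$, then $\beta=1$ and $\ell\le2\eta$, so the right side is at least $-C\eta$. If $u>\eta^4$, then $|\hat G|=1$, and the right side is at least $2C_0^2-\eta+\frac12\ell^2-2C_0\ell\ge-\eta$. For small $\eta$ the shield inequality holds with $\epsilon/2$. ∎

**Proposition 8.** *Let $q$ be continuous on $X^m$. Operator inequalities are understood on $C_c^\infty(X)$.*

*(i) If $m\ge1$ and $-4\Delta+R-q\ge0$, then $q$ has no $0$-shield.*

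*(ii) If $m\ge2$, $-2\Delta+R-q\ge0$, and $w>0$ is smooth, then $q+\mathcal W_3(w)$ has no $\Psi_m$-shield.*

*Proof.* We show that a counterexample to either statement in dimension $m$ gives a counterexample to (i) in dimension $m-1$, and a contradiction if $m=1$. Let $\bar q$ be the shielded function.

**The weight.** Shrink $X$ to a relatively compact neighbourhood of $\overline U$. The shield inequality has room to spare, so we may lower $q$ slightly and assume it is smooth. First Dirichlet eigenfunctions on the components give a positive supersolution $v$ of the relevant operator. Write $R_f=R-2\Delta f-|\nabla f|^2$.

In case (i), $f=2\log v$ gives $R_f\ge q$. In case (ii), $f=\log v+\frac12\log w$ gives
$$R_f\ge q+\mathcal W_0(w)+|\nabla f-\nabla\log w|^2 .$$
Consider a hypersurface with second fundamental form $A$ and with $H+f_\nu=h$. In case (ii), with $s=\partial_\nu\log w$,
$$(f_\nu-s)^2+|A|^2\ge(f_\nu-s)^2+\frac{(h-f_\nu)^2}{m-1}\ge\frac{(h-s)^2}m\ge\Psi_m(h)-3|s| .$$
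So in both cases every such hypersurface satisfies
$$R_f+|A|^2\ge\bar q+\Psi(h). \tag{8}$$

**Truncation.** Shrinking $X$ and renormalizing $\lambda$ and $G$, assume $|G|=1$ outside a compact subset of $U$. Choose smooth domains $U\Subset U_1\Subset U_2\Subset X_1\Subset X$. Choose a smooth $\beta$, with values in $[0,1]$, such that $\beta=1$ on $U_1$ and $\{\beta>0\}=U_2$.

Near $\partial U$, the shield inequality gives $2|d(1/\lambda)|\le1-\epsilon+C\lambda^{-2}$. Extend $1/\lambda$ by zero and put $u=\Theta(1/\lambda)$. Here $\Theta=\eta$ near $0$, $0\le\Theta'\le1$, and $\Theta(s)=s$ for $s\ge2\eta$.

The map $G/u$ is smooth on $X$ and equals $F$ where $1/\lambda\ge2\eta$. On the rest of $X_1$,
$$u^2\big(\bar q+\mathcal S_{\epsilon/2}(G/u)\big)\ge\epsilon/2-C\eta .$$
So for small $\eta$,
$$\bar q+\mathcal S_{\epsilon/2}(G/u)\ge0\quad\text{on }X_1. \tag{9}$$

**The bubble.** Put $h=G_1/u$. Minimize
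$$\int_{\partial^*\Omega\cap X_1}e^f-\int_\Omega e^fh$$
over all sets $\Omega\subset X_1$ of finite perimeter. A minimizer exists. By interior regularity for almost minimizing boundaries (see [E, Appendix A]), the regular part $\Sigma$ of its boundary in $X_1$ is a singular hypersurface with $H+f_\nu=h$.

The second variation formula and the Gauss equation give
$$\int_\Sigma e^f\big(2|\nabla\phi|^2+(R^\Sigma_f-R_f-|A|^2-h^2-2h_\nu)\phi^2\big)\ge0 .$$
Put $q'=\bar q+\Psi(h)+h^2+2h_\nu$. By (8),
$$\int_\Sigma e^f\big(2|\nabla\phi|^2+(R_f^\Sigma-q')\phi^2\big)\ge0\qquad\text{for }\phi\in C_c^\infty(\Sigma). \tag{10}$$

Let $x\in\overline{U_2}\setminus U_1$ with $G_1(x)\ge1/2$. Then $h\ge1/(4\eta)$ on a ball $B$ about $x$ whose radius $\varrho$ is independent of $x$ and $\eta$. Apply the divergence theorem to $e^f\nabla(\operatorname{dist}_x^2/2\varrho)$ on $B\setminus\Omega$. It shows that replacing $\Omega$ by $\Omega\cup B$ increases the weighted perimeter by at most $C\int_{B\setminus\Omega}e^f$. Hence $B\subset\Omega$ for small $\eta$. In the same way, points with $G_1\le-1/2$ are exterior to $\Omega$. Thus $|G_1|<1/2$ on $\overline\Sigma\cap(\overline{U_2}\setminus U_1)$.

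**The new shield.** Write $G=(G_1,G')$. We claim that $F'=G'/(\beta u)$ on $U_2$ is an ambient $0$-shield for $q'$.

On $\Sigma\cap U_1$ the inequality follows from (7) and (9). On $\Sigma\cap(U_2\setminus U_1)$ we have
$$q'\ge-\frac C\eta,\qquad|F'|^2\ge\frac{3}{4\beta^2\eta^2},\qquad\|dF'\|\le\frac{C}{\beta^2\eta},$$
so the inequality holds there for small $\eta$.

For almost every small $y$, the set $\{G'=y\}\cap\overline{U_2}$ is a compact 1-manifold that misses $\overline\Sigma\setminus\Sigma$ and is transverse to $\Sigma$. One of its endpoints lies in $\Omega$ exactly when $G_1>0$ there. The number of such endpoints is odd, because $G:\partial U_2\to S^{m-1}$ has odd degree. So this 1-manifold meets $\Sigma$ an odd number of times. The claim follows.

If $m=1$, this says that $\Sigma$ contains a point where $q'>0$, which contradicts (10).

If $m\ge2$, apply Lemma 7 with $\Lambda=\sup_{X_1}|\nabla f|$. It gives $w'>0$ such that $q'+\mathcal W_\Lambda(w')$ has a $0$-shield on $\Sigma$. Expanding $\int e^fw'|\nabla(\phi/\sqrt{w'})|^2\ge0$ gives
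$$2\int_\Sigma e^f|\nabla\phi|^2\ge\int_\Sigma e^f\,\mathcal W_\Lambda(w')\phi^2 .$$
Add this to (10) and substitute $\phi=e^{-f/2}\tilde\phi$. The result is
$$-4\Delta_\Sigma+R_\Sigma-q'-\mathcal W_\Lambda(w')\ge0.$$
So $\Sigma$ is a counterexample to (i) in dimension $m-1$. ∎

## 5. Proof of Theorem 3 and Theorem 1(a)

For any data set put $q=2(\mu-|J|)-n(n-1)$. The next lemma is essentially due to Eichmair [E], following Schoen–Yau and Andersson–Metzger.

**Lemma 9.** *Let $(N^n,g,k)$ be compact and oriented, with $\partial N=\partial_+\sqcup\partial_-$ and $H\pm\operatorname{tr}_{\partial N}k>0$ on $\partial_\pm\ne\emptyset$. Then there is a set $\Omega$ that contains a neighbourhood of $\partial_-$, misses a neighbourhood of $\partial_+$, and whose interior boundary is the closure of a singular hypersurface $\Sigma$ with $-2\Delta_\Sigma+R_\Sigma-q\ge0$.*

*Proof.* We use the following facts from [E, §3 and Appendix A], which hold in every dimension. For small $\varepsilon>0$ there is a smooth $u_\varepsilon$ on $\operatorname{int}N$ whose graph in $N\times\mathbb R$, with downward normal $\nu$, satisfies
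$$\theta:=H+\operatorname{tr}_{\rm graph}k=\varepsilon u_\varepsilon .$$
Moreover $|\varepsilon u_\varepsilon|\le C$, and $\pm u_\varepsilon\ge c/\varepsilon$ on fixed neighbourhoods of $\partial_\pm$. The graphs are uniformly almost minimizing boundaries. This class is compact, its members have singular sets of codimension at least $7$, and convergence is $C^{1,\alpha}$ near regular points of the limit.

For a normal variation with speed $\phi>0$, the variation formula for $\theta$ [EHLS, §2] reads
$$\frac{\delta\theta}\phi=\operatorname{div}Y-|Y|^2+\tfrac12R_{\rm graph}-\mu+\tfrac{n(n-1)}2-J(\nu)-\tfrac12|A+k^\top|^2+O(|\theta|),$$
where $Y=k(\nu,\cdot)^\top-\nabla\log\phi$. Downward translation has positive normal speed. Its normal part gives $\delta\theta=\varepsilon|\partial_{\mathbb R}^\top|^2\ge0$. Multiplying by the square of a test function and integrating by parts, we obtain
$$-2\Delta+R_{\rm graph}-q+C|\theta|\ge0 .$$

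A subsequence of the epigraphs converges. Upward translates of the limit converge monotonically to a cylinder $\Omega\times\mathbb R$. By a diagonal argument, this cylinder is a limit of epigraphs translated by heights $c_j$ with $\varepsilon_jc_j\to0$. Along this sequence $\theta\to0$ locally uniformly.

Let $\Sigma$ be the regular part of $\partial\Omega$. By elliptic regularity, the convergence is smooth near $\Sigma\times\mathbb R$. So $\Sigma$ is a MOTS, and $-2\Delta+R-q\ge0$ on $\Sigma\times\mathbb R$. Test functions that vary slowly in the $\mathbb R$ direction give the same inequality on $\Sigma$. ∎

Now let $\mathcal E$ be as in Theorem 3. Suppose $M$ contains it, and that the set in that theorem is compact and satisfies DEC, for a $D$ fixed below. Passing to a double cover and selecting one lift of $\mathcal E$, we may assume $M$ is oriented. Take $\mathcal B$ from Proposition 6.

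**Doubling across the lid.** In Fermi coordinates $s\le0$ near the lid, write
$$g=ds^2+g_s,\qquad k=k_{ss}ds^2+2\,ds\,\kappa_s+k_s^\top .$$
For large $\Lambda$, define a smooth even function $\phi$ by $\phi(0)=0$ and
$$\phi'(u)=-\tanh(\tan\Lambda u)\ \text{ for }|u|<\tfrac\pi{2\Lambda},\qquad\phi'(u)=-\operatorname{sign}u\ \text{ otherwise}.$$
Then $-\phi''\ge\Lambda(1-\phi'^2)$. Join two copies of $\mathcal B$ using the data
$$du^2+g_s,\qquad k_{ss}du^2+2\phi'\,du\,\kappa_s+k^\top_s,\qquad s=\phi(u).$$
The new walls are the preimages of the old ones under $u\mapsto s=\phi(u)$. They are smooth by (B4).

The new $2\mu$, $J$ and $H\pm\operatorname{tr}_{W_\pm}k$ are smooth functions of the position and of $\phi'$, and are affine in $\phi''$. When $\phi'=\pm1$ and $\phi''=0$, they take their original values, up to reflection. The coefficients of $\phi''$ are:

- for $2\mu$, the number $-2H_s$, where $H_s$ is the mean curvature of $\{s=\text{const}\}$;
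- for $J$, the 1-form $\kappa_s$;
- for a wall with outward-increasing defining function $\varrho$, a positive multiple of $\partial_s\varrho$. By (B4) this is bounded above by a negative constant.

All other changes are $O(1-\phi'^2)$. So (B2) persists for large $\Lambda$.

Put $a=(n-1)\phi'$, extended by $\pm(n-1)$ to the two halves. Since $\Psi_{n-1}(a)+a^2=n(n-1)\phi'^2$,
$$q+\Psi_{n-1}(a)+a^2-2|da|\ge2(\mu-|J|)_{\mathcal B}+2|\phi''|\big(H_s-|\kappa_s|-(n-1)\big)-C(1-\phi'^2).$$
By (B1) and (B3), for large $\Lambda$,
$$q+\Psi_{n-1}(a)+a^2-2|da|\ge c>0 \tag{11}$$
wherever (B1) holds. The constant $c$ depends only on the end.

**A compact domain.** Fix $\epsilon\le1/6$ with $(3(n-1)^2+1)\epsilon\le c/2$, and put $D=3/\epsilon+1$. Choose a cutoff $\beta_1$ on the double that equals $1$ on the collar $|u|\le\pi/2\Lambda$, is supported within distance $3/\epsilon$ of it, and has $|d\beta_1|\le\epsilon/2$. By our assumption on $M$, its support is compact and (11) holds there.

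Cut both halves along $\{z=Z\}$, with $Z$ large. Also cut them along a compact hypersurface, possibly empty, that removes the noncompact part of $M\setminus\operatorname{int}\mathcal E$. Make all cuts outside $\operatorname{supp}\beta_1$. Glue each cut to its mirror image.

This gives a compact manifold $N$ bounded by two closed walls. Smooth the data arbitrarily near the new seams, and add to $k$ a multiple of $g$ supported there so that (B2) holds. No energy condition is needed near these seams. Lemma 9 gives $\Sigma^{n-1}\subset N$.

**A shield on a cover.** The coordinates $\vartheta x'$ define a map $N\to\mathbb T^{n-2}$. Pass to the induced $\mathbb Z^{n-2}$-cover, where this map lifts to a proper map $\tilde x$ into $\mathbb R^{n-2}$. The inequality $-2\Delta+R_\Sigma-q\ge0$ lifts to the cover, because it is equivalent to the existence of a positive supersolution on each component [FS].

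Let $G=(a,\kappa\tilde x)$ and $\beta=\beta_1\,\chi(\kappa|\tilde x|/B_0)$. Take $B_0$ large and then $\kappa>0$ small. Then $|d\beta|\le\epsilon$. Wherever $0<\beta<1$ we have $|G|\ge1$ and $\|dG\|\le|G|^2/2$. So on $U=\{\beta>0\}$, with $\Psi=\Psi_{n-1}$,
$$\begin{aligned}
\mathcal S_\epsilon(G/\beta)&\ge\Psi(a)+(1-3\epsilon)\beta^{-2}|G|^2-2\beta^{-1}\|dG\|-\epsilon\\
&\ge\Psi(a)+(1-3\epsilon)a^2-2|da|-C\kappa-\epsilon .
\end{aligned}$$
By (11), $q+\mathcal S_\epsilon(G/\beta)\ge0$.

For small $y$, the set $U\cap G^{-1}(y)$ is a single arc in the collar, joining the two walls. For almost every such $y$ it misses the singular set and crosses the lift of $\Sigma$ transversally, hence an odd number of times. Thus $G/\beta$ is an ambient $\Psi_{n-1}$-shield for $q$.

Lemma 7 with $\Lambda=3$ now contradicts Proposition 8(ii). This proves Theorem 3.

In a complete manifold the set in Theorem 3 is compact, so (1) follows. Averaging (1) over sign changes of $\omega$ and $v$ gives the remaining inequalities in Theorem 1(a). ∎

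## 6. Proof of Theorem 1(b)

We use the Ricci form of the energy (compare [He]). Let
$$\mathcal G=\operatorname{Ric}_g-\tfrac12R_gg-\tfrac12(n-1)(n-2)g.$$
Its linearization at $b$ is divergence free and has trace $-(n-2)\delta\mu$. Since $\nabla^2r=rb$, formula (2) gives
$$E=-\frac1{n-2}\lim_{\rho\to\infty}\int_{r=\rho}\mathcal G(\nabla r,\nu). \tag{12}$$
For a slice of AdS, the Gauss equation gives $\mathcal G=O(r^{-2\tau})$. So $E=0$, and all charges vanish by part (a).

Conversely, assume $E=|\mathbf C|$. Choose a half-space chart with $\mathcal H(1/z,0)=0$. By part (a), $\mathcal H$ vanishes on all the null pairs $(1/z,\pm\partial_i)$.

**Step 1: multipliers.** Let $\mathcal V$ be the space of smooth variations $\eta=(\dot g,\dot\pi)$ such that:

- $\eta$ is supported in the union of $\mathcal E$ and a compact set;
- $|\eta|_*=O(r^{-\tau})$, and $\mathcal L\eta=0$ for large $r$.

Write $\mathcal H_\eta$ for the charges of $\eta$. Let $\dot\mu,\dot J$ be the linearized constraints at $(g,\pi)$, and put
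$$\mathcal A\eta=\big(\dot\mu,\ \dot J-\tfrac12\dot g(J^\sharp,\cdot)\big)=O(r^{-2\tau}).$$

*Claim.* If $\mathring K$ is a null pair with $\mathcal H(\mathring K)=0$, then there is a smooth pair $K=(N,Y)$ on $M$ with $N\ge|Y|$, $N\mu+J(Y)=0$, and
$$\mathcal H_\eta(\mathring K)=\int_M\langle K,\mathcal A\eta\rangle\qquad\text{for all }\eta\in\mathcal V. \tag{13}$$

Consider the Banach space of continuous pairs $f=(f_\mu,f_J)$ for which $r^{n+\sigma}|f|$ vanishes at infinity in $M$. On it define
$$d(f)=\sup r^{n+\sigma}\big(|J+f_J|-\mu-f_\mu\big)_+ .$$
This function is convex and Lipschitz, with $d(0)=0$. So $d'(f)=\lim_{s\downarrow0}d(sf)/s$ is sublinear and bounded.

The data $(g,\pi)+s\eta$ violate DEC by at most $(d(s\mathcal A\eta)+O(s^2))r^{-n-\sigma}$. Repair this with Lemma 5, apply part (a), and let $s\downarrow0$. We get $\mathcal H_\eta(\mathring K)\ge-Cd'(\mathcal A\eta)$, with $C$ independent of $\eta$.

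In particular $\mathcal H_\eta(\mathring K)$ depends only on $\mathcal A\eta$. The Hahn–Banach and Riesz theorems give a measure $K$ that satisfies (13) and $\int\langle K,f\rangle\ge-Cd'(f)$ for all $f$. Now $d'(f)=0$ when $f_\mu\ge|f_J|$. It also vanishes when $f$ is a compactly supported multiple of $(\mu,J)$, of either sign. This gives $N\ge|Y|$ and $N\mu+J(Y)=0$.

Taking $\eta$ compactly supported gives $\mathcal A^*K=0$. These equations say that $L_Yg=-2Nk$ and that $\nabla^2N$ is a linear expression in $(N,Y,\nabla Y)$. Elliptic bootstrapping shows that $K$ is smooth. The system is of finite type, so a solution that vanishes on an open set vanishes identically. The claim is proved.

Taking $\eta=\vartheta\mathcal Tf$ in (13) and using (2), we see that $K$ determines $\mathring K$. Hence linearly independent model pairs have linearly independent multipliers.

**Step 2: vacuum.** Suppose $\mu>0$ on an open set. Every multiplier from the claim then satisfies $Y=-NJ^\sharp/\mu$ and $|Y|=N$ there.

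Let $K,K'$ be the multipliers of $(1/z,\pm\partial_1)$. On a smaller open set we have $N>0$ and $K'=\phi K$ for some function $\phi$. The equations $L_Yg=-2Nk$ and $L_{Y'}g=-2N'k$ give $d\phi\odot Y^\flat=0$. So $\phi$ is locally constant. By unique continuation $K$ and $K'$ are linearly dependent, a contradiction.

Thus $\mu=0$ and $J=0$. By Choquet-Bruhat's theorem the data have a development with $\mathbf{Ric}=-n\mathbf g$. Solutions of $\mathcal A^*K=0$ extend to Killing fields of this development near $M$ [Mo].

**Step 3: the case $E=0$.** All charges vanish, so every null pair has a multiplier. The null pairs span the space of model pairs, which has dimension $(n+1)(n+2)/2$. The development therefore has the maximal number of Killing fields, and so has constant curvature $-1$.

Hence the universal cover $\tilde M$ immerses isometrically in AdS with second fundamental form $k$. The projection of $\tilde M$ to $\mathbb H^n$ does not decrease lengths. By completeness it is a covering map, hence a diffeomorphism. So $\tilde M\cong\mathbb R^n$ is an entire graph.

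Since $\mathcal E$ is simply connected, it lifts to $|\pi_1M|$ distinct ends of $\tilde M$. Since $\mathbb R^n$ has one end, $\tilde M=M$.

It remains to show that $E=|\mathbf C|$ forces $E=0$.

**Step 4: asymptotics of the Killing fields.** Taking linear combinations of multipliers, we obtain Killing fields $K_0,\dots,K_{n-1}$ that satisfy (13) for $\mathring K_0=(1/z,0)$ and $\mathring K_i=(0,\partial_i)$.

By the Gauss, Codazzi and Einstein equations, the spacetime Weyl tensor $\mathbf W$ is $O(r^{-\tau})$ along $\mathcal E$. For any Killing field, the spacetime jet $jK=(K,\boldsymbol\nabla K)$ satisfies the Killing transport equation along $M$. In adapted frames its coefficients differ from those of AdS by $O(r^{-\tau})$.

In AdS, the positive definite norm $|jK|=(|K|^2+\frac12|\boldsymbol\nabla K|^2)^{1/2}$ changes at logarithmic rate at most $1$. Gronwall's inequality along radial geodesics therefore gives
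$$c\,r^{-1}\le|jK|\le Cr\qquad\text{if }K\not\equiv0. \tag{14}$$

On a distant unit ball $B_1(p)$, the same comparison puts $jK$ within $Cr^{-\tau}|jK|$ of the jet of a model field. The model fields form a finite-dimensional space. So for every model pair $\mathring K$,
$$|jK-j\mathring K|(p)\le C\sup_f\Big|\int\langle K-\mathring K,f\rangle\Big|+Cr^{-\tau}|jK|(p), \tag{15}$$
where $f$ ranges over smooth pairs supported in $B_1(p)$ with $\|f\|_0\le1$.

For such an $f$, apply Lemma 4 in a half-space chart in which $p=(0,z_p)$ with $z_p\sim1/r(p)$. Then $\eta=\mathcal Tf$ belongs to $\mathcal V$ and is supported in $\{|x|+z\le Cz_p\}$, where $r\sim1/z$. Also $\mathcal A\eta=f+O(r^{-\tau}|\eta|_*)$. By (2), (13) and (14),
$$\Big|\int\langle K_\alpha-\mathring K_\alpha,f\rangle\Big|\le C\int_0^{Cz_p}z^{\tau-1}(z/z_p)^{n-1}z_p^{n-1}z^{-n}\,dz\le Cz_p^{\tau-1}.$$
With (15) this gives
$$|jK_\alpha-j\mathring K_\alpha|=O(r^{1-\tau}). \tag{16}$$

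**Step 5: the fields commute.** The model fields $\mathring K_\alpha$ commute. So $K=[K_\alpha,K_\beta]$ is $O(r^{2-\tau})=O(r^{1/2})$. By (15) with $\mathring K=0$, the same bound holds for $jK$.

Write $K=(N,Y)$ and $u=|N|+|Y|$. The Killing equations and Kato's inequality give, weakly,
$$\Delta u\ge(n-1)u-Cr^{1/2-\tau}.$$
Choose $1<s<\min(2,\tau-\frac12)$. By (5), both $r^{-s}$ and $r^{3/5}$ satisfy $(-\Delta+n-1)\phi\ge c\phi$ for large $r$.

Compare $u$ with $Cr^{-s}+\epsilon r^{3/5}$ and let $\epsilon\to0$. This gives $u=O(r^{-s})$. Then (15) gives $|jK|=O(r^{-s})$, and (14) forces $K=0$.

**Step 6: the energy vanishes.** Return to the original chart, and let
$$O_B=\{r\ge B,\ z\le r^{\tau-1}/B\}.$$
By (16), on $O_B$ the vectors $zK_\alpha$ are within $C/B$ of the orthonormal vectors $z\mathring K_\alpha$. Fix $B$ large.

The fields $K_\alpha/|K_1|_{\mathbf g}$, together with the unit normal to their span, form an almost orthonormal frame. Since the $K_\alpha$ are commuting Killing fields, they annihilate $|K_1|_{\mathbf g}$ and the components of $\mathbf W$ in this frame. So does
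$$Z=\sum_{i=1}^{n-1}\frac{x^i}{|x|}\Big(K_i-\frac{N_i}{N_0}K_0\Big),$$
where $N_\alpha$ is the lapse of $K_\alpha$. The field $Z$ is tangent to $M$, and in the Euclidean norm of $(x,z)$ it is close to $\partial/\partial|x|$.

Follow $Z$ from a point of $O_{B'}$ with $x\ne0$, where $B'\gg B$. Along the curve $|x|$ increases at a rate close to $1$. Since $|K_1|_{\mathbf g}\approx1/z$ is constant, $z$ stays within a factor $2$ of its initial value. Hence $r$ stays above half its initial value, the curve remains in $O_B$, and $r\to\infty$.

Along the curve, the components of $\mathbf W$ are constant and tend to zero. So $\mathbf W=0$ on $O_{B'}$. The Gauss equation then gives $\mathcal G=O(r^{-2\tau})$ there.

If $n\ge4$, then $\tau>2$. Since $z\le2r$, the set $O_{B'}$ contains every point of $\mathcal E$ with $r$ large, and (12) gives $E=0$.

If $n=3$, then on $\{r=\rho\}$ we have $1/z\ge c\rho\theta^2$, where $\theta$ is the angle from $-\omega$. So the part of this sphere outside $O_{B'}$ has area $O(\rho^{2-\tau})$. It contributes $O(\rho^{3-2\tau})=o(1)$ to (12), and again $E=0$.

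Step 3 now completes the proof of Theorem 1(b). ∎

*Proof of Corollary 2.* Apply Theorem 1 with $k=0$. In the equality case $M$ is complete and simply connected, and the Gauss equation shows that it has curvature $-1$. ∎
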